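\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
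\newcommand{\bb}{\mathsf{b}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Quartic rings and central values]{Poisson summation for quartic rings and central values of Dedekind zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that at least one quarter of the \(S_4\)-quartic fields \(K\), ordered by discriminant, satisfy \(\zeta_K(1/2)\ne0\). This follows from the Katz--Sarnak prediction for the one-level density, which we establish for Fourier support in \((-1/2,1/2)\) in subfamilies that together have density one. The main step identifies the nonzero frequencies that arise when Poisson summation is applied to the \(p\)-th zeta coefficient of a quartic ring. After a second Poisson summation, in Galois cohomology, they are again \(p\)-th zeta coefficients of quartic algebras, and the size \(X\) of the family is replaced by \(p^4/X\). The application to zeros uses the extended Riemann hypothesis, of which proofs have recently appeared in preprints. The results are also new as statements conditional on that hypothesis.
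\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:introduction}

\subsection{Background}
When orders are described by equations, the coefficients of their zeta functions become periodic functions on a lattice, and Poisson summation can be applied to them. Altu\u{g} \cite{Altug} used this for quadratic orders in his work on Langlands' Beyond Endoscopy proposal \cite{Langlands}. Deng and Espinosa \cite{DE1,DE2} treated cubic orders. They identified Yun's zeta function \cite{Yun} with a sum over overorders, deduced a uniform evaluation of the zero frequency, and pointed to quartic orders as the next case.

In arguments of this kind the zero frequency supplies the expected main term. The reach of the method is decided by the remaining frequencies, especially when the index of the coefficient runs over primes. This paper determines those frequencies, at a prime index, for the lattice that parametrizes all quartic rings.

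The resulting cancellation is strong enough to reach the central point. A conjecture of Serre predicts that \(\zeta_K(1/2)\ne0\) for every field \(K\) of degree \(n\) whose normal closure has group \(S_n\); see \cite[\S1]{SST2}. We prove this for an explicit positive proportion of such fields when \(n=4\).

\subsection{Main results}
For an \'etale \(\Q\)-algebra \(L\), let \(D_L\) be the absolute value of its discriminant. A \emph{specification} \(\Sigma\) consists of a finite set \(S\ni\infty\) of places and, for each \(v\in S\), a nonempty set \(\Sigma_v\) of \'etale quartic \(\Q_v\)-algebras. Let \(\CF_\Sigma\) be the set of isomorphism classes of \(S_4\)-quartic fields \(K\) with \(K\otimes\Q_v\in\Sigma_v\) for all \(v\in S\). Let \(\CF_\Sigma(X)\) be the subset with \(D_K\le X\). The family of all \(S_4\)-quartic fields is of this form.

We use the extended Riemann hypothesis (ERH): \emph{for every number field \(E\), all zeros of \(\zeta_E(s)\) with \(0<\Re s<1\) lie on \(\Re s=1/2\).} This statement is part of \cite[Theorem~1.1]{Liu}, whose introduction describes the preceding work of Alp\"oge and of OpenAI. Those proofs are recent preprints, and the reader may prefer to regard ERH as a hypothesis in the two theorems below and in Corollary~\ref{cor:class-group}. It enters only through Lemma~\ref{lem:prime-sum} and in Section~\ref{sec:proof}.

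\begin{theorem}[Main theorem]\label{thm:nonvanishing}
For every specification \(\Sigma\),
\[
\liminf_{X\to\infty}
\frac{\#\{K\in\CF_\Sigma(X):\zeta_K(1/2)\ne0\}}{\#\CF_\Sigma(X)}\ge\frac14 .
\]
For the fields counted in the numerator, \(\zeta_K(\sigma)<0\) for all \(0<\sigma<1\).
\end{theorem}

Write \(\zeta_K(s)=\zeta(s)L(s,\rho_K)\). The representation \(\rho_K\) is induced from a quadratic character of the cubic resolvent field, so \(L(s,\rho_K)\) is entire. Denote its nontrivial zeros by \(1/2+i\gamma\). For an even Schwartz function \(\phi\), put
\[
\mathcal D_X(K;\phi):=\sum_\gamma\phi\Bigl(\frac{\gamma\log X}{2\pi}\Bigr),
\qquad
\widehat\phi(u):=\int_\R\phi(t)e^{-2\pi itu}\,dt .
\]
We call \(\Sigma\) \emph{admissible} if \(\Sigma_\infty\) has one element and there are primes \(\ell,\ell'\in S\) at which \(\Sigma\) prescribes the unramified splitting types \((4)\) and \((3,1)\), respectively. A \(4\)-cycle and a \(3\)-cycle generate \(S_4\). Hence every \'etale quartic algebra satisfying an admissible specification is an \(S_4\)-field.

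\begin{theorem}\label{thm:density}
Let \(\Sigma\) be admissible, and let \(\Psi\in C_c^\infty(0,\infty)\) be nonnegative and nonzero. If \(\widehat\phi\) is supported in \((-1/2,1/2)\), then
\[
\frac{\sum_{K\in\CF_\Sigma}\Psi(D_K/X)\,\mathcal D_X(K;\phi)}
{\sum_{K\in\CF_\Sigma}\Psi(D_K/X)}
=\widehat\phi(0)-\frac{\phi(0)}2+O\Bigl(\frac{\log\log X}{\log X}\Bigr).
\]
\end{theorem}

The main term is the symplectic density of Katz and Sarnak \cite{KS}. Such a formula yields non-vanishing only when the support exceeds \(2/5\). Both theorems are proved in Section~\ref{sec:proof}.

They rest on a duality that does not use ERH. For an \'etale quartic algebra \(L\), let \(\lambda_L(p)+1\) be the number of primes of \(L\) of norm \(p\). Theorem~\ref{thm:duality} transforms a smooth sum of \(p\)-th coefficients over quartic rings of discriminant about \(X\) into \(Xp^{-2}\) times a weighted sum of the numbers \(\lambda_L(p)\). The new weights have total mass at most about \(p^4/X\), and they depend on \(p\) only through a smooth function of \(p^4/X\).

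\subsection{Previous work}
For quadratic fields, \"Ozl\"uk and Snyder \cite{OS} obtained a positive proportion of non-vanishing under the generalized Riemann hypothesis, and Soundararajan \cite{Sound} did so unconditionally. The idea of applying the Riemann hypothesis after Poisson summation is taken from \cite{OS}. For \(S_3\)-cubic fields, Shankar, S\"odergren and Templier \cite{SST2} proved that infinitely many central values are negative, and they computed the one-level density up to support \(2/5\). The closest earlier result is that of Ahlquist \cite{Ahlquist}, who obtains a positive proportion of cubic fields from the one-level density under the Riemann hypothesis.

For \(S_4\)-quartic fields ordered by discriminant, the symplectic density was known for small supports, well short of \(2/5\); see \cite{CK,SST1}. We know of no earlier positive-proportion theorem for this family, conditional or otherwise.

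Several ingredients of the proof are due to others. The parametrization and counting of quartic rings are Bhargava's \cite{HCL3,Bhargava}. The use of a \(b\)-function to remove singular terms from Poisson summation goes back to Sato and Shintani \cite{SS}; the zeta function of this lattice was studied by Yukie \cite{Yukie}. Fourier transforms of invariant functions modulo \(p\) were computed in general by Taniguchi and Thorne \cite{TT}. The appearance of the numbers \(\lambda_L(p)\) in the count of quartic fields with a given resolvent was found by Cohen and Thorne \cite{CT}. Our use of Poisson summation in Galois cohomology follows O'Dorney \cite{OD} and Alberts--O'Dorney \cite{AO}. What is added here is the composition of the two summation formulas for arbitrary local weights, and the argument of Section~\ref{sec:primes}, which bounds all lower-order terms without computing them.

\subsection{Sketch of the proof}
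Quartic rings correspond to pairs of conics, and the \(p\)-th coefficient counts their common points modulo \(p\). The Fourier transform of this count is supported on tensors of rank one. A typical dual lattice point of that shape defines a quartic algebra that is ramified at \(p\) although its cubic resolvent is not (Lemma~\ref{lem:rank-one}). At this stage the dual family changes with \(p\), so the sum over \(p\) shows no cancellation.

We therefore fix the cubic resolvent. The quartic algebras above it are described by a Galois cohomology group, on which we apply Poisson summation again. The local Fourier transform of the condition of being ramified at \(p\) is exactly \(\lambda_L(p)\) (Proposition~\ref{prop:local-transform}). The new family is independent of \(p\), and ERH gives cancellation over \(p\asymp P\). The error is about \(P^2\), which is smaller than \(X\) for \(P<X^{1/2}\).

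Two kinds of terms remain. The first comes from dual algebras that are not fields. It depends, up to an explicit factor, only on \(P^4/X\), so it can be estimated at the self-dual point \(X=P^2\), where ERH controls the original sum. The second comes from the singular frequencies. It satisfies a fixed differential equation in \(X\), for which the point \(X=P^2\) and Bhargava's theorem at \(X=\infty\) provide boundary conditions.

Section~\ref{sec:normalizations} collects the results that we quote. Sections~\ref{sec:resolvent} and~\ref{sec:lattice} give the two summation formulas. Section~\ref{sec:local} contains the calculation at \(p\), and Section~\ref{sec:duality} proves the duality. Section~\ref{sec:primes} sums it over primes, and Section~\ref{sec:proof} completes the proofs. Section~\ref{sec:application} gives an application to cubic fields.

\subsection{Further directions}
The support \(1/2\) is the natural limit of the duality, since beyond it the dual family is larger than the original one. Quintic fields require a different idea: our second summation uses the abelian normal subgroup of order four in \(S_4\). We also do not treat the trace formula for \(\GL_4\), whose elliptic terms involve only monogenic orders. It would be interesting to know whether its nonzero frequencies admit a comparable description.

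\section{Quartic rings and normalizations}\label{sec:normalizations}

The letters \(p\) and \(\ell\) denote primes, and \(\eps>0\) is arbitrarily small and may change from line to line. Implied constants may depend on \(\eps\), on \(\Sigma\), and on the fixed test functions. They never depend on \(X\), \(P\), or the modulus \(m\) introduced below.

\subsection{Pairs of ternary quadratic forms}
Let \(V\) be the twelve-dimensional space of pairs \(x=(A,B)\) of ternary quadratic forms, which we also view as Gram matrices. The group \(\GL_2\times\GL_3\) acts on \(V\) through
\[
G:=(\GL_2\times\GL_3)/\{(t^{-2},t)\}.
\]
Put \(\Gamma=G(\Z)\). The resolvent form of \(x\) is the binary cubic \(4\det(uA+vB)\). Its discriminant \(\Disc(x)\) is an irreducible polynomial of degree \(12\), and \((g_2,g_3)\) multiplies it by \(\det(g_2)^6\det(g_3)^8\). We call \(x\) \emph{nondegenerate} if \(\Disc(x)\ne0\). Sums over \(\Gamma\)-orbits always run over nondegenerate points.

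We give \(V(\Z_\ell)\) volume \(1\). Since \(\Disc\) is a squarefree polynomial,
\begin{equation}\label{eq:disc-volume}
\vol\{x\in V(\Z_\ell):\ell^j\mid\Disc(x)\}\ll\ell^{-j}\qquad(j=1,2).
\end{equation}

\begin{proposition}[{\cite{WY}, \cite{HCL3}}]\label{prop:parametrization}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}, leftmargin=2em]
\item Let \(F\) be a field of characteristic zero. The nondegenerate \(G(F)\)-orbits on \(V(F)\) correspond bijectively to \'etale quartic \(F\)-algebras \(L_x\), where \(\operatorname{Spec}L_x\) is the intersection \(A=B=0\). The stabilizer of \(x\) is \(\Aut L_x\). The resolvent form defines the cubic resolvent algebra \(k_x\) of \(L_x\).
\item Let \(R=\Z\) or \(\Z_\ell\). A nondegenerate \(x\in V(R)\) determines an order in \(L_x\) of discriminant \(\Disc(x)\). Every maximal order arises from exactly one \(G(R)\)-orbit, and its stabilizer in \(G(R)\) is all of \(\Aut L_x\).
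\item Whether \(x\) is maximal at \(\ell\) depends only on \(x\bmod\ell^2\). If it is, the two conics have no common component modulo \(\ell\). Their points of intersection then correspond to the primes of \(L_x\) above \(\ell\), with degree equal to the residue degree and multiplicity equal to the ramification index.
\end{enumerate}
\end{proposition}

Degenerate points are regarded as nonmaximal. Define
\[
a_p(x):=\#\{z\in\mathbb P^2(\F_p):A(z)=B(z)=0\}-1 .
\]
By (iii), we have \(a_p(x)=\lambda_{L_x}(p)\) whenever \(x\) is maximal at \(p\).

\subsection{Counting functions}
There are three nondegenerate real orbits \(V^{(0)},V^{(1)},V^{(2)}\), one for each signature. Fix one of them, \(V^{(i)}\), and fix \(\Psi\in C_c^\infty(0,\infty)\). For a \(\Gamma\)-invariant periodic function \(f\) on \(V(\Z)\), write \(\langle f\rangle\) for its mean value and put
\[
N(f;X):=\sum_{x\in\Gamma\backslash(V(\Z)\cap V^{(i)})}
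\frac{f(x)}{|\Gamma_x|}\,\Psi\Bigl(\frac{|\Disc x|}X\Bigr).
\]
Let \(\theta=X\,\partial/\partial X\). Applying \(\theta\) to \(N(f;X)\) replaces \(\Psi(t)\) by \(-t\Psi'(t)\), which has the same integral.

\begin{definition}\label{def:weight}
A \emph{weight of modulus \(m\)} is a product \(\omega=\prod_{\ell\mid m}\omega_\ell\) with the following properties. Each \(\omega_\ell\) is a \(G(\Z_\ell)\)-invariant function on \(V(\Z_\ell)\), periodic modulo \(\ell^{v_\ell(m)}\), with \(|\omega_\ell|\le1\). Moreover, \(L_x\) is an \(S_4\)-field for every nondegenerate \(x\in V(\Z)\) with \(\omega(x)\ne0\).
\end{definition}

\begin{theorem}[{\cite{Bhargava}, \cite[\S4]{BBP}}]\label{thm:counting}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}, leftmargin=2em]
\item There is \(c_i>0\) with the following property. If \(f\) is \(\Gamma\)-invariant and periodic, and its nondegenerate support consists of points defining \(S_4\)-fields, then
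\[
N(f;X)=c_i\langle f\rangle X\int_0^\infty\Psi(t)\,dt+o_f(X).
\]
\item For squarefree \(q\), there are \(O(Xq^{-2+\eps})\) orbits with \(|\Disc x|\le X\) that define an \(S_4\)-field and are nonmaximal at every prime dividing \(q\).
\item One has \(\#\CF_\Sigma(X)\sim cX\prod_{v\in S}\mu_v(\Sigma_v)\). Here \(c>0\), and each \(\mu_v\) is a probability measure of full support. The \(\mu_\ell\)-masses of the unramified types \((4)\) and \((3,1)\) are bounded below independently of \(\ell\).
\item With \(k\) running over \'etale cubic \(\Q\)-algebras,
\(\sum_{D_k\le Z}\#\Cl(k)[2]\ll Z^{1+\eps}\).
\end{enumerate}
\end{theorem}

In (iv), \(\Cl(k)\) is the product of the class groups of the factors of \(k\). For cubic fields the bound follows from Bhargava's mean value of \(\#\Cl(k)[2]\), and for the other algebras from genus theory.

\subsection{Sums over primes}
For an \'etale quartic algebra \(L\), let \(r(L)+1\) be its number of field factors.

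\begin{lemma}\label{lem:prime-sum}
Let \(h\) be smooth and supported in \([1,2]\), and let \(P\ge1\). Then
\[
\sum_p\frac{\log p}{\sqrt p}\lambda_L(p)h\Bigl(\frac pP\Bigr)
=r(L)\sqrt P\int h(u)\frac{du}{\sqrt u}+O\bigl(\|h\|_{C^2}\log 2D_L\bigr).
\]
\end{lemma}

\begin{proof}
Apply Mellin inversion to the logarithmic derivative of \((\zeta_L/\zeta)(1/2+s)\), and move the contour to \(\Re s=-1/4\). The pole at \(s=1/2\) gives the main term. The Mellin transform of \(h\) is \(O(\|h\|_{C^2}(1+|s|)^{-2})\). By ERH the other poles crossed lie on \(\Re s=0\). Their number in a unit interval at height \(t\), counted with multiplicity, is \(O(\log(D_L(2+|t|)))\), and the logarithmic derivative satisfies the same bound on the new contour. Higher prime powers contribute \(O(\|h\|_\infty)\).
\end{proof}

\section{Decomposition by cubic resolvent}\label{sec:resolvent}

This section rewrites a sum over integral orbits of fixed discriminant as a sum over Galois cohomology classes, and then dualizes it. It also gives the upper bounds needed later.

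\subsection{Local orbit counts}
Let \(f=\prod_\ell f_\ell\), where each \(f_\ell\) is a bounded \(G(\Z_\ell)\)-invariant function on \(V(\Z_\ell)\), equal to \(1\) for almost all \(\ell\). Extend \(f_\ell\) by zero to \(V(\Q_\ell)\). For an \'etale quartic \(\Q_\ell\)-algebra \(L\), choose a point \(x_L\) in its orbit and put
\[
O_\ell(f_\ell,j;L):=
\sum_{\substack{g\in G(\Z_\ell)\backslash G(\Q_\ell)\\ v_\ell(\Disc(gx_L))=j}}f_\ell(gx_L).
\]
The sum is finite, because nondegenerate \(G(\Z_\ell)\)-orbits are open and stabilizers are finite. By Proposition~\ref{prop:parametrization}(ii), \(O_\ell(1,0;L)\) is \(1\) if \(L\) is unramified and \(0\) otherwise.

The nondegenerate locus is a single geometric orbit. Hence the measure \(dx/|\Disc x|_\ell\) pulls back to the same Haar measure under every map \(g\mapsto gx_L\). It follows that
\begin{equation}\label{eq:jacobian}
\frac{O_\ell(f_\ell,j;L)}{|\Aut L|}
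=\frac{\ell^j}{\nu_\ell}\int_{\substack{L_x\simeq L\\ v_\ell(\Disc x)=j}}f_\ell(x)\,dx
\end{equation}
for a constant \(\nu_\ell\). Taking \(f_\ell=1\) and \(j=0\), and summing over \(L\), gives \(\nu_\ell=\vol\{\ell\nmid\Disc\}\gg1\).

The group \(G\) has class number one, so \(\Gamma\backslash G(\Q)\) is the restricted product of the sets \(G(\Z_\ell)\backslash G(\Q_\ell)\). Thus, for an \'etale quartic \(\Q\)-algebra \(L\) and an integer \(D\ge1\),
\begin{equation}\label{eq:local-global}
\sum_{\substack{x\in\Gamma\backslash V(\Z)\\ L_x\simeq L,\ |\Disc x|=D}}\frac{f(x)}{|\Gamma_x|}
=\frac1{|\Aut L|}\prod_\ell O_\ell(f_\ell,v_\ell(D);L\otimes\Q_\ell).
\end{equation}

\subsection{Poisson summation in Galois cohomology}
For an \'etale cubic algebra \(k\) over \(F=\Q\) or \(\Q_v\), let
\[
M_k:=\ker\bigl(\mathrm N:\operatorname{Res}_{k/F}\mu_2\to\mu_2\bigr).
\]
This is a self-dual Galois module of order four. It is a direct summand of \(\operatorname{Res}_{k/F}\mu_2\), so \(H^1(F,M_k)\) embeds in \(k^\times/k^{\times2}\). The torsor of a class \(\alpha\in H^1(F,M_k)\) is \(\operatorname{Spec}L_\alpha\), for a quartic algebra \(L_\alpha\) with resolvent \(k\).

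Since \(S_4=(\Z/2)^2\rtimes S_3\), the lifts to \(S_4\) of a homomorphism defining \(k\) are the cocycles with values in \(M_k\). Counting them gives, for every finitely supported function \(w\),
\begin{equation}\label{eq:torsors}
\sum_{L\text{ with resolvent }k}\frac{w(L)}{|\Aut L|}
=\kappa(k)\sum_{\alpha\in H^1(F,M_k)}w(L_\alpha),
\qquad
\kappa(k):=\frac1{|\Aut k|\,|H^0(F,M_k)|}.
\end{equation}

Now let \(k\) be defined over \(\Q\). For a function \(w_v\) on \(H^1(\Q_v,M_k)\), put
\[
\widehat w_v(\beta):=\frac1{|H^0(\Q_v,M_k)|}\sum_\alpha w_v(\alpha)(\alpha,\beta)_v ,
\]
where \((\ ,\ )_v\in\{\pm1\}\) is the local Tate pairing. Suppose that \(\ell\) is odd and \(k\) is unramified at \(\ell\). Then the unramified subgroup is its own annihilator and has order \(|H^0(\Q_\ell,M_k)|\). Its indicator function \(\one_\ur\) is therefore its own transform.

If \(w_\ell=\one_\ur\) for almost all \(\ell\), Poitou--Tate duality gives the Poisson formula
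\begin{equation}\label{eq:galois-poisson}
\sum_{\alpha\in H^1(\Q,M_k)}\prod_vw_v(\alpha)
=\sum_{\beta\in H^1(\Q,M_k)}\prod_v\widehat w_v(\beta);
\end{equation}
see \cite{AO,OD}. The usual ratio of global \(H^0\)-terms is \(1\) because \(M_k\) is self-dual. Both sums are finite.

Given \(f\), \(k\) and \(D\), set
\begin{equation}\label{eq:local-weights}
w_\ell(\alpha):=O_\ell(f_\ell,v_\ell(D);L_\alpha).
\end{equation}
Combining \eqref{eq:local-global}, \eqref{eq:torsors} and \eqref{eq:galois-poisson} proves the following.

\begin{proposition}\label{prop:resolvent-poisson}
For every function \(w_\infty\) of the signature,
\[
\sum_{\substack{x\in\Gamma\backslash V(\Z)\\|\Disc x|=D}}
\frac{f(x)\,w_\infty(L_x\otimes\R)}{|\Gamma_x|}
=\sum_k\kappa(k)\sum_{\beta\in H^1(\Q,M_k)}\widehat w_\infty(\beta)\prod_\ell\widehat w_\ell(\beta).
\]
\end{proposition}

\subsection{Upper bounds}
With the notation \eqref{eq:local-weights}, put
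\[
\mathcal M(f;D):=\sum_k\sum_{\beta\in H^1(\Q,M_k)}\prod_\ell|\widehat w_\ell(\beta)|.
\]
For \(p\ge5\), the discriminant of an \'etale cubic \(\Q_p\)-algebra has valuation \(0\), \(1\) or \(2\). For \(e\in\{0,1,2\}\), let \(\|f_p\|_e\) be the integral of \(|f_p|\) over those \(x\) for which the discriminant of \(k_x\) has valuation \(e\).

\begin{lemma}\label{lem:mass}
Let \(Z\ge1\).
\begin{enumerate}[label=\textup{(\roman*)}, leftmargin=2em]
\item If \(|f_\ell|\le1\) for all \(\ell\), and \(f_\ell=1\) for \(\ell\nmid2m\), then
\[
\sum_{D\le Z}\mathcal M(f;D)\ll m^\eps Z^{1+\eps}.
\]
In particular, there are \(O(Z^{1+\eps})\) orbits with \(0<|\Disc x|\le Z\).
\item For each prime \(p\ge5\) in \([P,2P]\), let \(f_p\) be bounded, invariant, and supported on \(p\mid\Disc\). Then
\[
\sum_p\ \sum_{\substack{x\in\Gamma\backslash V(\Z)\\|\Disc x|\le Z}}|f_p(x)|
\ll Z^{1+\eps}\max_p\bigl(P\|f_p\|_0+P\|f_p\|_1+P^2\|f_p\|_2\bigr).
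\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The resolvent form defines an order in \(k_x\) of discriminant \(\Disc(x)\). Hence \(k\) contributes to \(\mathcal M(f;D)\) only if \(D/D_k\) is the square of an integer. For such \(k\) and for \(\ell\nmid2mD\), we have \(\widehat w_\ell=\one_\ur\). By Kummer theory, the number of classes unramified outside \(2mD\) is \(O((mD)^\eps\#\Cl(k)[2])\).

At the other primes, \eqref{eq:jacobian} and \eqref{eq:torsors} give
\[
|\widehat w_\ell(\beta)|\ll\ell^{v_\ell(D)}I_\ell(v_\ell(D)),
\qquad
I_\ell(j):=\int_{\substack{k_x\simeq k\otimes\Q_\ell\\ v_\ell(\Disc x)=j}}|f_\ell(x)|\,dx .
\]
For \(D\le Z\), the pair \((k,D)\) therefore contributes
\[
\ll(mZ)^\eps\,Z\,\#\Cl(k)[2]\prod_{\ell\mid D}I_\ell(v_\ell(D)).
\]
For fixed \(k\), the sum of the last product over \(D\) is bounded by an Euler product. By \eqref{eq:disc-volume}, its factor is \(1+O(\ell^{-2})\) for \(\ell\nmid D_k\) and \(O(\ell^{-v_\ell(D_k)})\) for \(\ell\mid D_k\). At \(\ell=2,3\) we use here that \(v_\ell(D_k)\) is bounded. Thus \(k\) contributes
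\begin{equation}\label{eq:one-resolvent}
\ll(mZ)^\eps\,Z\,\frac{\#\Cl(k)[2]}{D_k}.
\end{equation}
Sum over \(D_k\le Z\) using Theorem~\ref{thm:counting}(iv). The orbit count follows from Proposition~\ref{prop:resolvent-poisson} with \(f=1\) and \(w_\infty=1\), since \(|\Gamma_x|\le24\).

(ii) Apply the same argument to the function \(|f_p|\), with all other local factors equal to \(1\). Only multiples \(D\) of \(p\) occur, and the Euler factor at \(p\) is now at most \(\|f_p\|_e\), where \(e=v_p(D_k)\). So the bound \eqref{eq:one-resolvent}, with \(m=1\), is multiplied by \(p^e\|f_p\|_e\). For fixed \(k\), there are \(O(P)\) primes with \(e=0\) and \(O(Z^\eps)\) primes with \(e>0\). Sum over \(p\) and then over \(k\).
\end{proof}

We shall use these bounds with smooth cutoffs. If \(c_D\ge0\) and \(\sum_{D\le Z}c_D\ll CZ^{1+\eps}\) for \(Z\ge1\), then dyadic summation gives
\begin{equation}\label{eq:dyadic}
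\sum_Dc_D\,(1+D/Z)^{-2}\ll CZ(1+Z)^\eps\qquad\text{for all }Z>0.
\end{equation}

\section{Poisson summation on the lattice}\label{sec:lattice}

Identify \(V\) with its dual by the pairing
\[
[(A,B),(A',B')]=\operatorname{tr}(AA')+\operatorname{tr}(BB').
\]
The dual action is given by \(g\mapsto{}^tg^{-1}\). The dual lattice \(V^*(\Z)\subset V(\Z)\) consists of the pairs with integral Gram matrices. It is \(\Gamma\)-stable and agrees with \(V(\Z)\) at odd primes. If \(f\) is periodic modulo \(m\), put
\[
f^\vee(y):=m^{-12}\sum_{x\in V(\Z/m\Z)}f(x)e^{2\pi i[x,y]/m}\qquad(y\in V^*(\Z)),
\]
and extend \(f^\vee\) by zero to \(V(\Z)\). If \(f\) is a product of \(G(\Z_\ell)\)-invariant local functions, then \(f^\vee\) is the product of their local transforms. Indeed, the units arising from the Chinese remainder theorem are absorbed by invariance under scalars.

Define
\[
\bb(s):=(s-1)^4\bigl(s-\tfrac34\bigr)^2\bigl(s-\tfrac56\bigr)^2
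\bigl(s-\tfrac76\bigr)^2\bigl(s-\tfrac54\bigr)^2 .
\]
This is a translate of the \(b\)-function of \(V\), which is computed in \cite{Kimura}. Explicitly, for a constant \(b_0\ne0\),
\begin{equation}\label{eq:b-function}
\Disc(\partial)\Disc(x)^{s-1}=b_0\,\bb(s)\Disc(x)^{s-2}.
\end{equation}

\begin{proposition}\label{prop:lattice-poisson}
There are smooth functions \(\Psi^*_0,\Psi^*_1,\Psi^*_2\) on \((0,\infty)\), depending only on \(\Psi\) and \(i\), such that
\begin{equation}\label{eq:dual-decay}
(t\partial_t)^a\Psi^*_j(t)\ll_{a,b}(1+t)^{-b}\qquad(a,b\ge0),
\end{equation}
and such that, for every \(\Gamma\)-invariant \(f\) periodic modulo \(m\),
\[
\bb(\theta)N(f;X)=X\sum_{j=0}^2\ \sum_{y\in\Gamma\backslash(V(\Z)\cap V^{(j)})}
\frac{f^\vee(y)}{|\Gamma_y|}\,\Psi^*_j\Bigl(\frac{X|\Disc y|}{m^{12}}\Bigr).
\]
\end{proposition}

\begin{proof}
Let \(G^1\) be the subgroup of \(G(\R)\) preserving \(|\Disc|\). It preserves Lebesgue measure, which we normalize to give \(V(\Z)\) covolume \(1\). Choose \(x_j\in V^{(j)}\) with \(|\Disc x_j|=1\). For a Schwartz function \(\Phi\), set
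\[
F_j(\Phi;t):=\int_{G^1}\Phi(t^{1/12}gx_j)\,dg .
\]
In the coordinates \(x=t^{1/12}gx_j\), Lebesgue measure on \(V^{(j)}\) is a constant multiple of \(dt\,dg\). Applying this to \((1+\|x\|)^{-13}\) shows that the integral converges, locally uniformly in \(t\). Applying it to the Euler derivatives of \(\Phi\) gives
\[
\int_0^\infty|(t\partial_t)^aF_j(\Phi;t)|\,t^b\,dt<\infty\qquad(a,b\ge0).
\]
A function of \(\log t\) that is integrable together with its derivative is bounded. Hence \(tF_j(\Phi;t)\) satisfies \eqref{eq:dual-decay}.

Choose \(\Phi\in C_c^\infty(V^{(i)})\) with \(F_i(\Phi;t)=\Psi(t)\), and put
\[
\Phi_1:=b_0^{-1}\Disc(\partial)(\Disc\cdot\,\Phi).
\]
Integration by parts and \eqref{eq:b-function} give
\[
\int|\Disc x|^{s-1}\Phi_1(x)\,dx=\bb(s)\int|\Disc x|^{s-1}\Phi(x)\,dx .
\]
By Mellin inversion, \(F_i(\Phi_1;t)=\bb(-t\partial_t)\Psi(t)\). The Fourier transform \(\widehat\Phi_1\) is \(\Disc\) times a Schwartz function. Thus \(\Psi^*_j(t):=F_j(\widehat\Phi_1;t)\) satisfies \eqref{eq:dual-decay}.

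For \(g\in G^1\), Poisson summation gives
\[
\sum_{x\in V(\Z)}f(x)\Phi_1(X^{-1/12}gx)
=X\sum_{y\in V^*(\Z)}f^\vee(y)\,\widehat\Phi_1\bigl(X^{1/12}\,{}^tg^{-1}y/m\bigr).
\]
Both \(\Phi_1\) and \(\widehat\Phi_1\) vanish at degenerate points. Integrate over \(G^1/\Gamma\) and unfold. This is justified by absolute convergence, since the number of orbits grows polynomially by Lemma~\ref{lem:mass}(i).
\end{proof}

The next lemma inverts the operator \(\bb(\theta)\).

\begin{lemma}\label{lem:ode}
Let \(U\) be smooth on \([X_0,\infty)\). Suppose that \(\theta^aU(X)=cX+o(X)\) as \(X\to\infty\), for every \(a\ge0\). Suppose also that
\[
|c|X_0\le C,\qquad
|\theta^aU(X_0)|\le C\quad(0\le a\le3),\qquad
|\bb(\theta)U(X)|\le C(X/X_0)^{1/2}\quad(X\ge X_0).
\]
Then \(U(X)-cX\ll_\eps C(X/X_0)^{5/6+\eps}\) for \(X\ge X_0\).
\end{lemma}

\begin{proof}
List the roots of \(\bb\) as \(e_1\le\dots\le e_{12}\), so that \(e_4=5/6\) and \(e_5=1\). Put \(U_0=U-cX\) and \(U_j=(\theta-e_j)U_{j-1}\). Every \(U_j\) is \(o(X)\), and \(U_{12}=\bb(\theta)U\) because \(\bb(1)=0\).

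For \(j\ge5\), the function \(X^{-e_j}U_{j-1}(X)\) tends to zero. Therefore
\[
U_{j-1}(X)=-X^{e_j}\int_X^\infty U_j(u)u^{-e_j-1}\,du .
\]
Descending induction gives \(U_4(X)\ll C(X/X_0)^{1/2}\). For \(j\le4\), use instead
\[
U_{j-1}(X)=(X/X_0)^{e_j}U_{j-1}(X_0)+X^{e_j}\int_{X_0}^XU_j(u)u^{-e_j-1}\,du .
\]
Here \(U_{j-1}(X_0)\ll C\) and \(e_j\le5/6\). So the bound \(O(C(X/X_0)^{5/6+\eps})\) passes from \(U_j\) to \(U_{j-1}\).
\end{proof}

\begin{corollary}\label{cor:smooth-count}
For every weight \(\omega\) of modulus \(m\) and every \(X\ge1\),
\[
N(\omega;X)=c_i\langle\omega\rangle X\int_0^\infty\Psi(t)\,dt+O(m^{13}X^{5/6+\eps}).
\]
\end{corollary}

\begin{proof}
Proposition~\ref{prop:lattice-poisson}, Lemma~\ref{lem:mass}(i), and \eqref{eq:dyadic} with \(Z=m^{12}/X\) give \(\bb(\theta)N(\omega;X)\ll m^{13}\). Apply Lemma~\ref{lem:ode} with \(X_0=1\). Its hypothesis at infinity is Theorem~\ref{thm:counting}(i).
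\end{proof}

\section{The local calculation at \texorpdfstring{\(p\)}{p}}\label{sec:local}

Throughout this section \(p\ge5\). We apply the two Fourier transforms in succession to \(a_p\). Let \(\CY\subset V(\Z_p)\) be the set of points whose reduction is a nonzero tensor of rank one, that is, a pair \((a\,zz^t,b\,zz^t)\) with \(z\in\F_p^3\) and \((a,b)\in\F_p^2\) nonzero. These reductions form one \(G(\F_p)\)-orbit, and \(\vol(\CY)\asymp p^{-8}\).

\begin{lemma}\label{lem:fourier-ap}
One has
\[
a_p^\vee(y)=
\begin{cases}
p^{-1}+p^{-2},&y\equiv0\pmod p,\\
p^{-2},&y\in\CY,\\
0,&\text{otherwise}.
\end{cases}
\]
Moreover, the integral of \(1+|a_p|\) over the nonmaximal points of \(V(\Z_p)\) is \(O(p^{-2})\).
\end{lemma}

\begin{proof}
For \(z\in\mathbb P^2(\F_p)\), the equations \(A(z)=B(z)=0\) define a subspace of codimension two. Its annihilator is \(\F_p^2\otimes zz^t\). Two of these annihilators meet only at \(0\). Summing over \(z\) and subtracting the transform of the constant \(1\) gives the formula.

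A nonmaximal point has \(p^2\mid\Disc\), so these points have volume \(O(p^{-2})\). We have \(|a_p|\le3\) unless the two forms modulo \(p\) share a linear factor or are linearly dependent. These two loci have dimensions \(8\) and \(7\), and hence volume \(O(p^{-4})\). On them \(a_p\ll p\), except at \(x\equiv0\), where \(a_p\ll p^2\) and the volume is \(p^{-12}\).
\end{proof}

\begin{lemma}\label{lem:rank-one}
Every \(y\in\CY\) satisfies \(v_p(\Disc y)\ge8\). Moreover:
\begin{enumerate}[label=\textup{(\roman*)}, leftmargin=2em]
\item The points of \(\CY\) with \(v_p(\Disc y)\ge9\) have volume \(O(p^{-9})\).
\item The points of \(\CY\) for which \(k_y\) is a totally ramified field have volume \(O(p^{-10})\).
\item \(O_p(\one_\CY,8;L)\) equals \(1\) if \(L\) is ramified and its cubic resolvent is unramified. It equals \(0\) otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
By transitivity modulo \(p\), we may work in the residue class
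\[
y=(A,pB),\qquad A=z_1^2+pA_1,
\]
where \(A_1\) and \(B\) are arbitrary integral forms. Then \(\Disc y=p^6\Disc(A,B)\). Let \(A_0,B_0\) be the restrictions of \(A_1,B\) to \(z_1=0\), and write
\[
\det(uA_0+vB_0)=q_0u^2+q_1uv+q_2v^2 .
\]
Up to a unit, \(\Delta:=q_1^2-4q_0q_2\) is the resultant of \(A_0\) and \(B_0\). Expansion along the first row gives
\begin{align*}
\det(uA+vB)&=u\det(puA_0+vB_0)+\det(puA_1+vB)\\
&=\bigl(p^2q_0+O(p^3)\bigr)u^3+\bigl(pq_1+O(p^2)\bigr)u^2v
+\bigl(q_2+O(p)\bigr)uv^2+(\det B)v^3 ,
\end{align*}
where \(O(p^j)\) denotes an element of \(p^j\Z_p\). Let \(\delta\) be the discriminant of this cubic; it is a unit multiple of \(\Disc(A,B)\). The formula for the discriminant of a binary cubic gives
\begin{equation}\label{eq:delta}
\delta\equiv p^2q_2^2\Delta\pmod{p^3},
\qquad\text{and}\qquad
\delta\equiv-4p^3q_1^3\det B\pmod{p^4}\quad\text{if }p\mid q_2 .
\end{equation}
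The first congruence shows that \(v_p(\Disc y)\ge8\), with equality exactly when \(p\nmid q_2\Delta\). This proves (i).

If \(p\nmid q_2\), the cubic has a simple root modulo \(p\), so \(k_y\) has a factor \(\Q_p\). Suppose now that \(k_y\) is totally ramified. Then \(p\mid q_2\), and \(v_p(\delta)\) is even. The second congruence in \eqref{eq:delta} forces \(p\mid q_1\det B\). The polynomial \(q_2=\det B_0\) is irreducible and does not divide \(q_1\det B\). These two conditions therefore have relative volume \(O(p^{-2})\), which proves (ii).

For (iii), suppose first that \(v_p(\Disc y)=8\). Then \(k_y\) has a factor \(\Q_p\) and its discriminant has even valuation, so it is unramified. Let \(z\) be a geometric point of \(A=B=0\), written in primitive integral coordinates. Its reduction satisfies \(z_1=0\) and \(B_0(z)=0\). Since \(p\nmid\Delta\), the value \(A_1(z)\) is a unit. The equation \(z_1^2=-pA_1(z)\) now shows that \(z_1\) has valuation \(1/2\). Thus inertia moves all four points, and the discriminant of \(L_y\) has valuation at least \(2\). As \(v_p(\Disc(A,B))=2\), the pair \((A,B)\) is maximal. In particular, \(O_p(\one_\CY,8;L)\) vanishes unless \(L\) is ramified with unramified resolvent.

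Conversely, let \(L\) be ramified with unramified resolvent. Tame inertia then acts by a double transposition, so the discriminant of \(L\) has valuation \(2\). Passing from \((A,pB)\) to \((A,B)\) enlarges the rank-two lattice spanned by the forms to the unique overlattice of index \(p\) that consists of integral forms. The smaller lattice is recovered from the larger one and the line spanned by \(A\) modulo \(p\). Hence the cosets counted by \(O_p(\one_\CY,8;L)\) correspond bijectively to pairs consisting of
\begin{itemize}[leftmargin=2em]
\item a coset \(G(\Z_p)g\) for which \(gx_L\) is integral and maximal, and
\item a member of rank one in the pencil of \(gx_L\) modulo \(p\).
\end{itemize}
By Proposition~\ref{prop:parametrization}(ii) there is exactly one such coset. By part (iii) of the same proposition, its conics meet modulo \(p\) in two geometric points, each with multiplicity two. The square of the line through these points vanishes on the intersection scheme, so it lies in the pencil by Max Noether's theorem. It is defined over \(\F_p\). It is the only double line in the pencil, because every member passes through both points. The count is therefore \(1\).
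\end{proof}

\begin{proposition}\label{prop:local-transform}
Let \(k\) be an \'etale cubic \(\Q_p\)-algebra, and put \(w(\alpha)=O_p(a_p^\vee,8;L_\alpha)\) for \(\alpha\in H^1(\Q_p,M_k)\). If \(k\) is ramified, then \(w=0\). If \(k\) is unramified, then
\[
\widehat w(\beta)=p^{-2}\lambda_{L_\beta}(p)\,\one_\ur(\beta).
\]
\end{proposition}

\begin{proof}
A point divisible by \(p\) has \(v_p(\Disc)\ge12\). So Lemmas~\ref{lem:fourier-ap} and~\ref{lem:rank-one}(iii) give \(w=0\) for ramified \(k\), and \(w=p^{-2}(1-\one_\ur)\) for unramified \(k\). In the second case put \(n_0=|H^0(\Q_p,M_k)|\). Then \(|H^1(\Q_p,M_k)|=n_0^2\), and
\[
\widehat w(\beta)=p^{-2}\bigl(n_0\one_{\beta=0}-\one_\ur(\beta)\bigr).
\]
The torsor \(\operatorname{Spec}L_\beta\) has \(n_0\) rational points if \(\beta=0\), and none otherwise. For unramified \(\beta\), its number of rational points is \(\lambda_{L_\beta}(p)+1\).
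\end{proof}

\section{The duality formula}\label{sec:duality}

For a function \(W\) on \((0,\infty)\), put
\[
\|W\|:=\max_{0\le a\le2}\ \sup_{t>0}\,(1+t)^2|(t\partial_t)^aW(t)|.
\]

\begin{theorem}[Duality]\label{thm:duality}
Let \(\omega\) be a weight of modulus \(m\). There are smooth functions \(W_{L,D}\), indexed by \'etale quartic algebras \(L\) and integers \(D\ge1\) and independent of \(p\) and \(X\), such that for all \(p\nmid6m\) and \(X\ge1\),
\begin{equation}\label{eq:duality}
\bb(\theta)N(\omega a_p;X)
=\frac X{p^2}\sum_{p\nmid D}\sum_L
W_{L,D}\Bigl(\frac{DX}{p^4m^{12}}\Bigr)\lambda_L(p)+R_p(X).
\end{equation}
Here \(W_{L,D}=0\) unless \(L\) is unramified at all primes not dividing \(2mD\). For \(Z,P\ge1\), one has
\begin{equation}\label{eq:duality-bounds}
\sum_{D\le Z}\sum_L\|W_{L,D}\|\ll m^\eps Z^{1+\eps},
\qquad
\sum_{\substack{P\le p\le2P\\p\nmid6m}}|R_p(X)|\ll m^{13}P^{2+\eps}.
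\end{equation}
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:lattice-poisson} to \(\omega a_p\). This function has modulus \(mp\), and its transform is \(\omega^\vee a_p^\vee\). By Lemmas~\ref{lem:fourier-ap} and~\ref{lem:rank-one}, only points with \(v_p(\Disc y)\ge8\) occur. Let \(R_p(X)\) be the contribution of those with \(v_p(\Disc y)\ge9\).

Let \(f_p\) be the restriction of \(a_p^\vee\) to this last set. The same lemmas give
\[
\|f_p\|_0+\|f_p\|_1\ll p^{-11},\qquad\|f_p\|_2\ll p^{-12}.
\]
We have \(|\omega^\vee|\le1\). Thus Lemma~\ref{lem:mass}(ii) and \eqref{eq:dyadic}, with \(Z=(2mP)^{12}/X\), yield
\[
\sum_p|R_p(X)|\ll X\cdot\frac{(mP)^{12+\eps}}X\cdot P^{-10}.
\]
This is the second bound in \eqref{eq:duality-bounds}.

To define \(W_{L,D}\), form the local functions \(w_\ell\) of \eqref{eq:local-weights} from \(f=\omega^\vee\) and \(D\). Let \(w_{\infty,t}\) take the value \(\Psi_j^*(t)\) on the signature of \(V^{(j)}\). Put
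\[
W_{L,D}(t):=\sum_{\substack{(k,\beta)\\L_\beta\simeq L}}
\kappa(k)\,\widehat w_{\infty,t}(\beta)\prod_\ell\widehat w_\ell(\beta).
\]
For \(\ell\nmid2mD\), the factor \(\widehat w_\ell\) is \(\one_\ur\) if \(k\) is unramified at \(\ell\), and is zero otherwise. This gives the assertion about ramification. The first bound in \eqref{eq:duality-bounds} follows from Lemma~\ref{lem:mass}(i) and \eqref{eq:dual-decay}.

The dual points not included in \(R_p(X)\) have \(|\Disc y|=p^8D\) with \(p\nmid D\). For them the argument of \(\Psi^*_j\) is \(t=DX/(p^4m^{12})\). Apply Proposition~\ref{prop:resolvent-poisson} to the function \(\omega^\vee a_p^\vee\), the discriminant \(p^8D\), and the archimedean weight \(w_{\infty,t}\). At every place other than \(p\), the local transform is the one in the definition of \(W_{L,D}(t)\). At \(p\), Proposition~\ref{prop:local-transform} shows that it is \(p^{-2}\lambda_{L_\beta}(p)\) times that one. Summing over \(D\) proves \eqref{eq:duality}.
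\end{proof}

\section{Cancellation over primes}\label{sec:primes}

Let \(h\) be smooth and supported in \([1,2]\), with \(\|h\|_{C^2}\le1\). All estimates in this section are uniform in \(h\). Put
\[
\Pi(L;P):=\sum_p\frac{\log p}{\sqrt p}\lambda_L(p)h\Bigl(\frac pP\Bigr).
\]
We first estimate the average of this sum over rings, and then pass to fields.

\subsection{The sum over rings}
For a weight \(\omega\) of modulus \(m\), and for \(X,P\ge1\), define
\[
T(X,P):=\sum_{p\nmid6m}\frac{\log p}{\sqrt p}h\Bigl(\frac pP\Bigr)N(\omega a_p;X).
\]

\begin{lemma}\label{lem:primal}
One has
\begin{equation}\label{eq:primal-comparison}
T(X,P)=\sum_{x\in\Gamma\backslash(V(\Z)\cap V^{(i)})}
\omega(x)\Psi\Bigl(\frac{|\Disc x|}X\Bigr)\Pi(L_x;P)
+O\bigl((mPX)^\eps XP^{-1/2}\bigr).
\end{equation}
Consequently, \(\theta^aT(X,P)\ll_a(mPX)^\eps X\) for every \(a\ge0\).
\end{lemma}

\begin{proof}
All stabilizers in the sum are trivial, since each \(L_x\) is an \(S_4\)-field. There are \(O(X^{1+\eps})\) orbits, and the primes dividing \(6m\) contribute \(O(P^{-1/2}\log6m)\) to each \(\Pi(L_x;P)\). For the other primes, \(a_p(x)=\lambda_{L_x}(p)\) unless \(x\) is nonmaximal at \(p\). Apply Lemma~\ref{lem:mass}(ii) to the restriction \(f_p\) of \(3+|a_p|\) to the nonmaximal points. By Lemma~\ref{lem:fourier-ap}, each \(\|f_p\|_e\) is \(O(p^{-2})\). This proves \eqref{eq:primal-comparison}.

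Since \(r(L_x)=0\), Lemma~\ref{lem:prime-sum} gives \(\Pi(L_x;P)\ll\log2X\). This proves the last assertion for \(a=0\). Applying \(\theta\) only changes \(\Psi\).
\end{proof}

\begin{proposition}\label{prop:rings}
For \(P\ge1\) and \(X\ge P^2\),
\[
T(X,P)\ll XP^{-1/2}+m^{13}X^{5/6+\eps}P^{1/3}.
\]
\end{proposition}

\begin{proof}
\smallskip\noindent\emph{1. The dual sum.}
In this step \(X,P\ge1\) are arbitrary. Put \(Y=P^4/X\), and insert \eqref{eq:duality} in \(\bb(\theta)T(X,P)\). The terms \(R_p(X)\) contribute \(O(m^{13}P^{3/2+\eps})\). A pair \((L,D)\) contributes
\[
\frac X{P^2}\sum_{p\nmid6mD}\frac{\log p}{\sqrt p}\lambda_L(p)\,h_{L,D}\Bigl(\frac pP\Bigr),
\qquad
h_{L,D}(u):=\frac{h(u)}{u^2}\,W_{L,D}\Bigl(\frac D{u^4m^{12}Y}\Bigr).
\]
We have
\[
\|h_{L,D}\|_{C^2}\ll\|W_{L,D}\|\Bigl(1+\frac D{m^{12}Y}\Bigr)^{-2}.
\]
Also \(\log2D_L\ll\log2mD\), since \(L\) has degree four and is unramified outside \(2mD\). Restore the primes dividing \(6mD\), and apply Lemma~\ref{lem:prime-sum}. Each of these operations gives an error \(O(\|h_{L,D}\|_{C^2}\log2mD)\) in the sum over \(p\). By \eqref{eq:duality-bounds} and \eqref{eq:dyadic}, the total error is
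\[
\ll XP^{-2}\cdot m^{12}Y(mP)^\eps\ll m^{13}P^{2+\eps}.
\]
Hence
\begin{equation}\label{eq:dual-sum}
\bb(\theta)T(X,P)=XP^{-3/2}\,\mathcal G(P^4/X)+O(m^{13}P^{2+\eps}),
\end{equation}
where
\[
\mathcal G(Y):=\sum_D\sum_Lr(L)\int h(u)\,W_{L,D}\Bigl(\frac D{u^4m^{12}Y}\Bigr)u^{-5/2}\,du .
\]
For fixed \(\omega\), \(h\) and \(\Psi\), this is a function of \(Y\) alone.

\smallskip\noindent\emph{2. The self-dual point.}
For \(Y\le1\), the bounds \eqref{eq:duality-bounds} and \eqref{eq:dyadic} give \(\mathcal G(Y)\ll m^{13}Y\). For \(Y\ge1\), apply \eqref{eq:dual-sum} with the same \(\omega\) and \(h\) at the point \((X,P)=(Y,Y^{1/2})\). Its left side is \(O(m^\eps Y^{1+\eps})\) by Lemma~\ref{lem:primal}. Thus \(Y^{1/4}\mathcal G(Y)\ll m^{13}Y^{1+\eps}\). In both ranges,
\[
\mathcal G(Y)\ll m^{13}Y^{3/4}(1+Y)^\eps .
\]
Substituting this back into \eqref{eq:dual-sum}, we obtain
\begin{equation}\label{eq:inhomogeneous}
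\bb(\theta)T(X,P)\ll m^{13}P^{2+\eps}(X/P^2)^{1/4}\qquad(X\ge P^2).
\end{equation}

\smallskip\noindent\emph{3. Integration.}
Fix \(P\). By Theorem~\ref{thm:counting}(i), \(\theta^aT(X,P)=cX+o(X)\) as \(X\to\infty\), for every \(a\ge0\). By Lemma~\ref{lem:fourier-ap}, \(\langle a_p\rangle=a_p^\vee(0)\ll p^{-1}\), so \(c\ll P^{-1/2}\). Lemma~\ref{lem:primal} and \eqref{eq:inhomogeneous} verify the other hypotheses of Lemma~\ref{lem:ode}, with \(X_0=P^2\) and \(C\ll m^{13}P^{2+\eps}\). Therefore
\[
T(X,P)-cX\ll m^{13}P^{2+\eps}(X/P^2)^{5/6+\eps},
\]
which is the required bound.
\end{proof}

\subsection{The sum over fields}
Let \(\Sigma\) be admissible, and let \(V^{(i)}\) be the real orbit that it prescribes. For squarefree \(q\) with no prime factor in \(S\), let \(\omega_q\) be the indicator function of the following conditions:
\begin{itemize}[leftmargin=2em]
\item at each prime \(\ell\in S\), the point \(x\) is maximal and \(L_x\otimes\Q_\ell\in\Sigma_\ell\);
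\item at each prime \(\ell\mid q\), the point \(x\) is nonmaximal.
\end{itemize}
The first condition defines a compact open set. Hence \(\omega_q\) is a weight of modulus \(O(q^2)\). Proposition~\ref{prop:parametrization}(ii) and inclusion--exclusion give, for every function \(F\) on fields,
\begin{equation}\label{eq:sieve}
\sum_{K\in\CF_\Sigma}\Psi\Bigl(\frac{D_K}X\Bigr)F(K)
=\sum_q\mu(q)\sum_{x\in\Gamma\backslash(V(\Z)\cap V^{(i)})}
\omega_q(x)\Psi\Bigl(\frac{|\Disc x|}X\Bigr)F(L_x).
\end{equation}
If \(F(K)\ll X^\eps\) for \(D_K\ll X\), then Theorem~\ref{thm:counting}(ii) bounds the terms with \(q>Q\) by \(O(X^{1+\eps}/Q)\), for \(1\le Q\le X\).

\begin{theorem}\label{thm:fields}
Let \(\Sigma\) be admissible.
\begin{enumerate}[label=\textup{(\roman*)}, leftmargin=2em]
\item If \(\eta>0\) and \(X^\eta\le P\le X^{1/2-\eta}\), then
\[
\sum_{K\in\CF_\Sigma}\Psi(D_K/X)\,\Pi(K;P)\ll_\eta X^{1-\eta/200}.
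\]
\item For every prime \(p\),
\[
\sum_{K\in\CF_\Sigma}\Psi(D_K/X)\,\lambda_K(p)\ll X/p+p^{26}X^{1-1/200}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Use \eqref{eq:sieve} with \(F(K)=\Pi(K;P)\), which is \(O(\log2X)\) by Lemma~\ref{lem:prime-sum}. For \(q\le Q\), apply \eqref{eq:primal-comparison} and Proposition~\ref{prop:rings}. The total is
\[
\ll X^\eps\bigl(XQ^{-1}+QXP^{-1/2}+Q^{27}X^{5/6}P^{1/3}\bigr).
\]
Since \(X^{5/6}P^{1/3}\le X^{1-\eta/3}\), the choice \(Q=X^{\eta/100}\) proves (i).

(ii) The bound is trivial for the finitely many primes in \(S\cup\{2,3\}\). For any other \(p\), let \(a_p^{\max}\) be the restriction of \(a_p\) to the points maximal at \(p\). It is periodic modulo \(p^2\) and bounded by \(3\). By Lemma~\ref{lem:fourier-ap}, its mean is \(O(1/p)\). Sieving only at the primes other than \(p\), we see that the sum in (ii) equals
\[
\sum_{p\nmid q}\mu(q)N(\omega_qa_p^{\max};X).
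\]
We have \(\langle\omega_q\rangle\ll q^{-2+\eps}\) by \eqref{eq:disc-volume}. Apply Corollary~\ref{cor:smooth-count} for \(q\le Q\) and the tail bound for \(q>Q\). The result is
\[
\ll X/p+p^{26}Q^{27}X^{5/6+\eps}+X^{1+\eps}/Q.
\]
Take \(Q=X^{1/170}\).
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
By Theorem~\ref{thm:counting}(iii), the denominator is asymptotic to a positive multiple of \(X\). Let \(\lambda_K(p^j)\) be the trace of the \(j\)-th power of Frobenius on the inertia invariants of \(\rho_K\). It is at most \(3\) in absolute value, and for \(j=1\) it agrees with the earlier definition. The conductor of \(\rho_K\) is \(D_K\asymp X\). The explicit formula \cite[Chapter~5]{IK} gives
\[
\mathcal D_X(K;\phi)=\widehat\phi(0)
-\frac2{\log X}\sum_p\sum_{j\ge1}\frac{\log p}{p^{j/2}}\lambda_K(p^j)\,
\widehat\phi\Bigl(\frac{j\log p}{\log X}\Bigr)+O\Bigl(\frac1{\log X}\Bigr).
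\]
The terms with \(j\ge3\) contribute \(O(1/\log X)\).

Consider \(j=2\). The standard representation of \(S_4\) has Frobenius--Schur indicator \(1\). Under ERH, the Chebotarev theorem for the normal closure of \(K\) \cite{LO} therefore gives
\[
\sum_{p\le u}\lambda_K(p^2)\log p=u+O\bigl(\sqrt u\,\log^2(uX)\bigr).
\]
Estimate the primes \(p\le(\log X)^6\) trivially, and use partial summation for the rest. For each \(K\), the terms with \(j=2\) contribute
\[
-\int_0^\infty\widehat\phi(u)\,du+O\Bigl(\frac{\log\log X}{\log X}\Bigr)
=-\frac{\phi(0)}2+O\Bigl(\frac{\log\log X}{\log X}\Bigr).
\]

It remains to prove that
\begin{equation}\label{eq:first-powers}
\sum_{K\in\CF_\Sigma}\Psi\Bigl(\frac{D_K}X\Bigr)
\sum_p\frac{\log p}{\sqrt p}\lambda_K(p)\,\widehat\phi\Bigl(\frac{\log p}{\log X}\Bigr)\ll X .
\end{equation}
Choose \(0<\eta\le10^{-4}\) such that \(\widehat\phi\) is supported in \([-1/2+\eta,1/2-\eta]\). Choose a smooth \(h_0\) supported in \([1,2]\) with \(\sum_Ph_0(u/P)=1\) for \(u\ge2\), where \(P\) runs over \(1,\sqrt2,2,2\sqrt2,\dots\). The functions
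\[
h(u)=h_0(u)\,\widehat\phi\Bigl(\frac{\log uP}{\log X}\Bigr)
\]
have uniformly bounded \(C^2\)-norms, and they vanish for \(P>X^{1/2-\eta}\). By Theorem~\ref{thm:fields}(i), the \(O(\log X)\) pieces with \(P\ge X^\eta\) contribute \(O(X^{1-\eta/200}\log X)\). By Theorem~\ref{thm:fields}(ii), the other pieces contribute
\[
\ll\sum_{p\le2X^\eta}\frac{\log p}{\sqrt p}\bigl(X/p+p^{26}X^{1-1/200}\bigr)\ll X .
\]
This proves \eqref{eq:first-powers}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonvanishing}]
Suppose first that \(\Sigma\) is admissible. Let \(\psi\ge0\) be smooth, even, nonzero, and compactly supported in \((-1/4,1/4)\). Put \(\phi=(\widehat\psi/\widehat\psi(0))^2\). Then \(\phi\ge0\), \(\phi(0)=1\), and \(\widehat\phi\) is supported in \((-1/2,1/2)\). Moreover,
\[
\widehat\phi(0)=\frac{\int\psi^2}{(\int\psi)^2}.
\]
This tends to \(2\) as \(\psi\) tends to the indicator function of \((-1/4,1/4)\).

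The functional equations of \(\zeta_K\) and \(\zeta\) have sign \(+1\), and \(\zeta(1/2)\ne0\). Hence, if \(\zeta_K(1/2)=0\), then \(L(s,\rho_K)\) vanishes at \(1/2\) to order at least two. By ERH every \(\gamma\) is real. So \(\mathcal D_X(K;\phi)\ge0\) for all \(K\), and \(\mathcal D_X(K;\phi)\ge2\) when \(\zeta_K(1/2)=0\). By Theorem~\ref{thm:density}, the upper limit of the \(\Psi\)-weighted proportion of fields with \(\zeta_K(1/2)=0\) is at most
\[
\frac12\Bigl(2-\frac12\Bigr)=\frac34 .
\]
Let \(\Psi\) increase to the indicator function of \((0,1)\), and use Theorem~\ref{thm:counting}(iii). This proves the lower bound \(1/4\) for admissible \(\Sigma\).

For general \(\Sigma\), partition \(\CF_\Sigma\) according to the signature and the local algebras at all primes \(\ell\le z\) outside \(S\). A part is admissible as soon as the types \((4)\) and \((3,1)\) both occur among these primes. By Theorem~\ref{thm:counting}(iii), the admissible parts have total relative density tending to \(1\) as \(z\to\infty\). The lower bound holds in each of them, and therefore in \(\CF_\Sigma\).

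Finally, suppose that \(\zeta_K(1/2)\ne0\). By ERH, \(\zeta_K\) has no zero in \((0,1)\). It tends to \(-\infty\) as \(\sigma\to1^-\), so it is negative on this interval.
\end{proof}

\section{Application to class group characters of cubic fields}\label{sec:application}

The constant in Theorem~\ref{thm:nonvanishing} does not depend on \(\Sigma\). It therefore persists in subfamilies that can be approximated in density by finitely many local conditions. We record one example.

\begin{corollary}\label{cor:class-group}
Order by \(D_k\) the pairs \((k,\chi)\), where \(k\) is a non-Galois cubic field and \(\chi\) is a character of order two of \(\Cl(k)\). The pairs with \(L(1/2,\chi)\ne0\) have lower density at least \(1/4\).
\end{corollary}

\begin{proof}
Call a quartic field \emph{overramified} at a prime if its splitting type there is \((1^21^2)\), \((2^2)\) or \((1^4)\). Call it overramified at \(\infty\) if it is totally complex. By Heilbronn's correspondence \cite{Heilbronn}, in the form used in \cite{Bhargava}, the pairs \((k,\chi)\) correspond bijectively to the nowhere overramified \(S_4\)-quartic fields \(K\). Under this correspondence \(D_K=D_k\), and \(\rho_K\) is induced from \(\chi\). In particular, \(L(s,\chi)=L(s,\rho_K)\).

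Let \(\Sigma_z\) exclude overramification at \(\infty\) and at the primes \(\ell\le z\). Bhargava \cite{Bhargava} proves that the nowhere overramified fields have positive density, equal to the product of their local densities. Their relative density in \(\CF_{\Sigma_z}\) thus tends to \(1\) as \(z\to\infty\). Apply Theorem~\ref{thm:nonvanishing} to \(\Sigma_z\), and let \(z\to\infty\).
\end{proof}

\end{document}
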